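\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The lattice point problem in classical groups of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the number of elements of norm at most $T$ in a lattice in $SO_0(p,q)$, $SU(p,q)$ or $Sp(p,q)$. Leaving aside $SO_0(1,q)$ and $SU(1,q)$, we show that this number is $cT^h+O(T^{h-2+\epsilon})$ once $q$ is large in terms of $p$ and $\epsilon$. This holds for every lattice and every centre, and the exponent $h-2$ cannot be lowered. As a special case, the best exponent in the lattice point problem for quaternionic hyperbolic $q$-space is $4q+o(1)$, whereas the spectral method gives $4q+1-o(1)$. The proof uses additive combinatorics to reduce the count to a Euclidean sphere problem, which is solved by a mean value estimate for theta integrals over approximate groups.
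\end{abstract}
\maketitle

\section{Introduction.}

\subsection{Background}

Let $G$ be a connected, noncompact, simple Lie group of matrices and let $\Gamma$ be a lattice in $G$. Write $\|\cdot\|$ for the Hilbert--Schmidt norm. For $g_1,g_2\in G$ put
\[
N(T)=|\{\gamma\in\Gamma:\|g_1\gamma g_2\|\le T\}|.
\]
By the work of W. Duke, Z. Rudnick and P. Sarnak \cite{DRS} and of A. Eskin and C. McMullen \cite{EM}, $N(T)$ is asymptotic to the volume of the ball divided by the covolume of $\Gamma$. For the groups considered here this volume grows like a power $T^h$. The lattice point problem asks for which $\delta$ one has
\begin{equation}\label{eq:problem}
N(T)=cT^h+O(T^{h-\delta}).
\end{equation}
For groups of integer matrices $\|\gamma\|^2$ is an integer, and this forces $\delta\le2$.

Let $d$ be the dimension of the symmetric space of $G$. In rank one, \eqref{eq:problem} is the hyperbolic lattice point problem, and every $\delta<h/(d+1)$ is admissible after the terms coming from small eigenvalues are added. This is due to A. Selberg for the hyperbolic plane and to P. Lax and R. Phillips \cite{LP} for real hyperbolic spaces. The general case was proved by R. Bruggeman, R. Miatello and N. Wallach in \cite{BMW}. As the dimension grows, $h/(d+1)$ tends to $1$.

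In higher rank the general estimates are those of A. Gorodnik and A. Nevo \cite{GN} and of Gorodnik, Nevo and G. Yehoshua \cite{GNY}. They convert a spectral gap into a saving $\delta$ which is at most $h/(2d+2)$. For the groups below this is about $1/2$. Stronger results for the particular lattice $SL_n(\Z)$ can be found in \cite{BL} and \cite{CDK}. The main result of this paper is that, for classical groups of fixed rank and growing dimension, the best value of $\delta$ tends to $2$.

\subsection{Statement of results.}

Let $\F$ be $\R$, $\mathbb C$ or the quaternions $\mathbb H$, and let $m=\dim_\R\F$. Correspondingly, let $G\subset GL_{p+q}(\F)$ be $SO_0(p,q)$, $SU(p,q)$ or $Sp(p,q)$, defined by the matrix $J=\operatorname{diag}(I_p,-I_q)$. Put
\[
h=p(mq+m-2).
\]

\begin{thm}\label{thm:main}
Suppose that $p\ge2$ or $\F=\mathbb H$, and let $\epsilon>0$. There exists $q_0=q_0(p,\epsilon)$ such that for all $q\ge q_0$, all lattices $\Gamma\subset G$ and all $g_1,g_2\in G$,
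\[
N(T)=\frac{c_G}{\Vol(\Gamma\backslash G)}T^h+O(T^{h-2+\epsilon}).
\]
Here $c_G>0$ depends only on $G$ and its Haar measure.
\end{thm}

The matching lower bound is elementary.

\begin{thm}\label{thm:lower}
Let $\Gamma$ be the lattice of elements of $G$ with entries in $\Z$, $\Z[i]$ or $\Z[i,j,k]$ respectively, and let $g_1=g_2=1$. Then there is no $c$ for which $N(T)=cT^h+o(T^{h-2})$.
\end{thm}

The case $p=1$ of Theorem \ref{thm:main} reads as follows.

\begin{cor}\label{cor:quat}
Let $\epsilon>0$, let $q\ge q_0(1,\epsilon)$ and let $\Gamma$ be a lattice in $Sp(1,q)$. For any points $z,w$ of quaternionic hyperbolic $q$-space, with curvatures in $[-4,-1]$,
\[
|\{\gamma\in\Gamma:\cosh\operatorname{dist}(z,\gamma w)\le R\}|=c_\Gamma R^{4q+2}+O(R^{4q+\epsilon}).
\]
\end{cor}

For comparison, the exponent obtained in \cite{BMW} is $4q+1-1/(4q+1)+\epsilon$.

\begin{rem}
Theorems \ref{thm:main} and \ref{thm:lower} determine the best exponent up to a quantity which tends to $0$ as $q\to\infty$. We do not determine it exactly for any fixed $q$, and we obtain nothing for small $q$. The $q_0$ given by the proof is doubly exponential in $1/\epsilon$.
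\end{rem}

\begin{rem}
The hypothesis of Theorem \ref{thm:main} is equivalent to $mp^2\ge4$. Some such condition is necessary. In the integer lattice of $SO_0(1,q)$ the norm of $\gamma$ is a function of one entry, so $N(T)$ has jumps of order $T^{h-1}$.
\end{rem}

\subsection{Lattice points in ellipsoids}

The Euclidean counterpart of Theorem \ref{thm:main} is the error term $O(R^{r-2})$ for the number of points of an arbitrary lattice in a ball of radius $R$ in $\R^r$. It was obtained by V. Bentkus and F. G\"otze \cite{BG} for $r\ge9$ and by G\"otze \cite{Go} for $r\ge5$. Another proof is contained in the work of P. Buterus, F. G\"otze, T. Hille and G. Margulis \cite{BGHM}. We use two ideas from these papers. The first is that the parameters at which a theta series is large repel each other. The second is to estimate the error by the mean value, over a scalar parameter, of a bilinear majorant of the theta series. In those papers both ideas depend on the additive structure of a Euclidean lattice. An orbit of $\Gamma$ has no such structure, so substitutes have to be proved.

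\subsection{Outline of the paper and of the proof.}

The norm of $g\in G$ is determined by its upper left $p\times p$ block, which is a point of $\R^r$ with $r=mp^2$. Hence $N(T)$ counts points in a Euclidean ball. In Section \ref{sec:setup} the characteristic function of this ball is replaced by a very smooth function plus a sum of oscillating functions near the boundary. We then cut each $\gamma$ at its midpoint. This turns the oscillating terms into bilinear integrals over two well spread measures in a space $\R^D$, where $D$ grows with $q$.

These integrals are estimated in Section \ref{sec:integrals}. In subsection \ref{sub:decomp} one of the measures is split into pieces whose large Fourier coefficients lie in an approximate group. The losses in this step are large, but they are repaid with an exponent proportional to $D$. It follows that most projections of each piece to $\R^r$ have a spectrum whose sumsets are almost as sparse as a lattice. Subsection \ref{sub:theta} contains the mean value estimate for theta integrals, which is where $r\ge4$ is needed. It is applied in subsection \ref{sub:sphere}. The Theorems are deduced in Section \ref{sec:proof}. Section \ref{sec:volume}, which is independent of Sections \ref{sec:integrals} and \ref{sec:proof}, contains the volume estimates and the treatment of the very smooth term.

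\section{Set up.}\label{sec:setup}

From now on $mp^2\ge4$, and
\[
r=mp^2,\qquad D=mp(p+q),\qquad A=4r,\qquad \ell=32p+r.
\]
Fix $0<\eta\le1/(16p)$. We always assume that $q$ is large in terms of $p$ and $\eta$, and that $R$ is large in terms of all other data. Constants in $\ll$ and $O(\cdot)$ may depend on $G,\Gamma,g_1,g_2$ and $\eta$. The letter $C$ denotes constants which depend only on $p$. We write $B(Y)$ for the open ball of radius $Y$ about $0$, and $kE$ for the $k$-fold sumset of a set $E$. Put $e(u)=\exp(2\pi iu)$ and $\widehat\mu(\xi)=\int e(x\cdot\xi)\,d\mu(x)$.

Spaces of matrices carry the inner product $x\cdot y=\operatorname{Re}\operatorname{tr}(x^*y)$. In this way $\Mat_p(\F)=\R^r$ and $\Mat_{(p+q)\times p}(\F)=\R^D$. For $x,y\in\R^D$ let
\[
\ip xy=x^*Jy\in\R^r,\qquad \Omega=\{x:\ip xx=I_p\},\qquad o=\begin{pmatrix}I_p\\0\end{pmatrix}.
\]
Every point of $\Omega$ has the form $gou$, with $g\in G$ and $u\in\Mat_p(\F)$ unitary. For $x\in\Omega$ we have $\|x\|^2=2\|\ip ox\|^2-p$.

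Let $K$ be the group of unitary matrices in $G$. Let $d_\theta$ act as the hyperbolic rotation by $\theta_i$ in the coordinates $i$ and $p+i$, for $1\le i\le p$. Each $g\in G$ lies in $Kd_\theta K$ for a unique $\theta=\theta(g)$ with $\theta_1\ge\dots\ge\theta_p\ge0$. The singular values of $\ip o{go}$ are the numbers $\cosh\theta_i$, and
\begin{equation}\label{eq:norm}
\|g\|^2=4\|\ip o{go}\|^2+q-3p.
\end{equation}
The half sum $\rho$ of the positive roots is given by $2\rho_i=m(p+q-2i+2)-2$, so that $\sum_i2\rho_i=h$. Put $z=g_1^{-1}o$ and $w=g_2o$. Then $\ip o{g_1\gamma g_2o}=\ip z{\gamma w}$. For a function $f$ on $\R$ define
\[
S_R(f)=\sum_{\gamma\in\Gamma}f\bigl(\|\ip z{\gamma w}\|^2/R^2\bigr).
\]

\subsection{Smoothing.}

Fix a smooth nonincreasing function $f_*$ which is $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$, and let $f(u)=f_*(R^2(u-1))$. If $\mathcal N(R)$ is the number of $\gamma$ with $\|\ip z{\gamma w}\|\le R$, then
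\begin{equation}\label{eq:sandwich}
\mathcal N(R)\le S_R(f)\le\mathcal N\bigl(\sqrt{R^2+1}\bigr).
\end{equation}
Fix a smooth real function $\psi$ supported in $[-1,1]$, with $\int\psi=1$ and $\int\psi(u)u^k\,du=0$ for $1\le k\le\ell$. Let $\psi_V(u)=V\psi(Vu)$ and $f_V=f*\psi_V$.

A smooth function $\beta$ is called a \emph{$V$-bump} if it is supported in $|u-1|\le3/V$, satisfies $\beta^{(k)}\ll_kV^k$ for all $k\ge0$, and is orthogonal to all polynomials of degree less than $\ell$.

\begin{lem}\label{lem:bumps}
There exists $U\in[R^{1/(8p)},2R^{1/(8p)}]$ such that $f-f_U$ is a sum of $O(\log R)$ functions, each of which is a $V$-bump for some $R^{1/(8p)}\le V\le R^2$.
\end{lem}

\begin{proof}
Let $V_i=2^{-i}R^2$ and choose $n$ so that $U=V_n$ is in the stated range. Then
\[
f-f_U=(f-f_{V_0})+\sum_{0\le i<n}(f_{V_i}-f_{V_{i+1}}).
\]
The conditions on supports and derivatives are clear. The Fourier transform of $(f-f_V)'$ is $\widehat{f'}(\sigma)(1-\widehat\psi(\sigma/V))$, which vanishes to order $\ell+1$ at $0$. Hence that of $f-f_V$ vanishes to order $\ell$.
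\end{proof}

\subsection{Unfolding and Fourier transforms}

Let $M=5p\sqrt R$. A positive measure on $\R^D$ is called \emph{admissible} if it is concentrated on $B(M)$, has mass at most $1$, and gives mass at most $R^AM^{-D}$ to every ball of radius $1$. For a $V$-bump $\beta$ put $\Phi(a)=\beta(\|a\|^2/R^2)$, $a\in\R^r$, and
\[
\mathcal I(\beta)=\sup\int\left|\int\Phi(\ip xy)\,e(t_0\cdot\ip xy)\,d\mu(x)\right|d\nu(y).
\]
The supremum is over admissible $\mu,\nu$ and over $t_0\in\R^r$ with $\|t_0\|\le R^{-1+\eta/2}$.

\begin{lem}\label{lem:admissible}
There exists $c>0$ such that, for all $g\in G$, the measure
\[
\mu_g=cR^{-h/2}\sum_{\gamma\in\Gamma,\ \|g^{-1}\gamma z\|<M}\delta_{g^{-1}\gamma z}
\]
is admissible. The same holds for the measure $\nu_g$ defined with $w$ in place of $z$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:volume}(c) the sum has $O(M^h)$ terms, uniformly in $g$. Consider the points $x=g^{-1}\gamma z$ in a unit ball with centre $x_0\in B(M+1)$. Divide them into $O(M^r)$ classes, according to the unit cube which contains $\ip{x_0}x$. If $x$ and $x'$ are in the same class, then
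\[
\ip x{x'}=I_p+\ip{x_0}{x'-x}+\ip{x-x_0}{x'-x}=O(1).
\]
As $\Gamma$ is discrete, each class comes from $O(1)$ elements $\gamma$. So the ball has mass $O(M^{r-h})$. This suffices because $D-h\le3r$.
\end{proof}

\begin{lem}\label{lem:unfold}
If $\beta$ is a $V$-bump with $V\ge R^{1/(8p)}$, then
\[
S_R(\beta)\ll R^{h+r\eta}\,\mathcal I(\beta)+R^{h-2}.
\]
\end{lem}

\begin{proof}
For $x,y\in\Omega$ write $\ip xy=Pu$, with $P$ positive definite and $u$ unitary. The midpoint
\[
c(x,y)=(x+yu^*)(2+2P)^{-1/2}
\]
lies in $\Omega$ and satisfies $c(gx,gy)=gc(x,y)$. Choose a smooth $\chi\ge0$, supported in $[0,2p]$, with $\int_G\chi(\|\ip o{go}\|^2)\,dg=1$. Put $\omega(x,y)=\chi(\|\ip o{c(x,y)}\|^2)$. Then
\begin{equation}\label{eq:partition}
\int_G\omega(g^{-1}x,g^{-1}y)\,dg=1\qquad\text{for all }x,y\in\Omega.
\end{equation}
Suppose that $\omega(x,y)\Phi(\ip xy)\ne0$. Then $\|P\|\le2R$, and $c(x,y)=gou'$ where $u'$ is unitary and $g$ has operator norm at most $2\sqrt{2p}$. Since $\ip{c(x,y)}x=((1+P)/2)^{1/2}$, we get
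\[
\|g^{-1}x\|^2\le2\|\ip{c(x,y)}x\|^2\le3pR.
\]
Thus $x\in B(M)$, and in the same way $y\in B(M)$.

Next we remove the nearly singular blocks. Let $\eta'>0$ be a constant to be chosen, and put $\vartheta(Z)=f_*(R^{-2\eta'}\|Z^{-1}\|^2-1)$ for $Z\in\Mat_p(\F)$, with $\vartheta=0$ on singular matrices. If $\vartheta(a/R)\ne1$, the least singular value of $a$ is $O(R^{1-\eta'})$. By Lemma \ref{lem:volume}(c), inserting the factor $\vartheta(\ip z{\gamma w}/R)$ changes $S_R(\beta)$ by $O(R^{h-2\rho_p\eta'})$. This is $O(R^{h-2})$ when $q$ is large. Using \eqref{eq:partition} and unfolding, we obtain
\begin{equation}\label{eq:unfold}
S_R(\beta)=\frac{R^h}{c^2}\int_{\Gamma\backslash G}\iint\Phi(\ip xy)\,\vartheta(\ip xy/R)\,\omega(x,y)\,d\mu_g(x)\,d\nu_g(y)\,dg+O(R^{h-2}).
\end{equation}

It remains to separate the variables. For $X_1,X_2,Z\in\Mat_p(\F)$ let $Q=(ZZ^*)^{1/2}$ and
\[
W(X_1,X_2,Z)=\chi_1(X_1,X_2,Z)\,\vartheta(Z)\,\chi\bigl(\|(X_1+X_2Z^*Q^{-1})(2/R+2Q)^{-1/2}\|^2\bigr).
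\]
Here $\chi_1$ is a fixed smooth function of compact support which is $1$ when all three arguments have norm at most $5p$. In \eqref{eq:unfold} the factor $\vartheta\omega$ may be replaced by
\[
W\bigl(\ip ox/\sqrt R,\ \ip oy/\sqrt R,\ \ip xy/R\bigr).
\]
On the support of $W$ the eigenvalues of $ZZ^*$ lie between $R^{-2\eta'}/2$ and $O(1)$. By the holomorphic functional calculus, the derivatives of $W$ of order $k$ are $O_k(R^{C_1k\eta'})$ for an absolute constant $C_1$. Take $\eta'=\eta/(4C_1)$. Then
\[
\widehat W(\zeta)\ll_k(1+R^{-\eta/4}\|\zeta\|)^{-k}\qquad(\zeta\in\R^{3r}).
\]
Insert the Fourier inversion formula for $W$ in \eqref{eq:unfold}. The range $\|\zeta\|>R^{\eta/2}$ is negligible, and $\|\widehat W\|_1\ll R^{r\eta}$. Each remaining $\zeta$ produces a character in $x$, a character in $y$, and a factor $e(t_0\cdot\ip xy)$ with $\|t_0\|\le R^{-1+\eta/2}$. The character in $x$ is a combination, with coefficients $\pm1,\pm i$, of four functions with values in $[0,1]$. Multiplying $\mu_g$ by such a function leaves it admissible. Since $\Gamma\backslash G$ has finite volume, the Lemma follows.
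\end{proof}

\section{Bounding the bilinear integrals}\label{sec:integrals}

The group $\Gamma$ plays no part in this section. The following Theorem will be a consequence of Propositions \ref{prop:decomp} and \ref{prop:sphere}.

\begin{thm}\label{thm:bilinear}
If $\beta$ is a $V$-bump with $R^{1/(8p)}\le V\le R^2$, then $\mathcal I(\beta)\ll R^{-2+C\eta}$.
\end{thm}

The two Propositions are linked by the following notion. A complex measure $\kappa$ on $\R^r$, of total variation at most $1$, is called \emph{$j$-sparse} if there is an open symmetric set $\cT\supset B(1/R)$ such that
\begin{gather}
|\widehat\kappa(t)|\le R^{-A}\quad\text{for all }t\in B(R^2)\setminus\cT,\label{eq:S1}\\
j\cT\text{ contains no }t\text{ with }R^{-1+\eta}\le\|t\|\le R^{-\eta}.\label{eq:S2}
\end{gather}

\subsection{Decomposition of the measure.}\label{sub:decomp}

For $\xi\in\R^D$ let $[\xi]\in\Z^D$ be the vector of integer parts of the coordinates of $M\xi$. The fibres of this map are cubes of side $1/M$, which we call cells. In the next two Lemmas, $\mu$ is a probability measure on $B(M)$ such that
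\begin{equation}\label{eq:spread}
\text{every ball of radius $1$ has mass at most }R^{2A}M^{-D}.
\end{equation}
The first Lemma is a form of the large sieve.

\begin{lem}\label{lem:sieve}
If the points $\xi_s$ lie in distinct cells and in one ball of radius $2$, then $\sum_s|\widehat\mu(\xi_s)|^2\ll R^{2A}$.
\end{lem}

\begin{proof}
By duality it is enough to bound $\int|F|^2d\mu$, where $F(x)=\sum_sc_se(x\cdot\xi_s)$ and $\sum|c_s|^2=1$. The frequencies lie in a ball of radius $2$, so $|F|^2\ll|F|^2*|\phi|$ for a fixed even Schwartz function $\phi$. By \eqref{eq:spread},
\[
\int|F|^2d\mu\ll R^{2A}M^{-D}\int|F(x)|^2(1+\|x\|/M)^{-D-1}dx.
\]
Each $\xi_s$ is within $1/M$ of only $O(1)$ others. Majorising a ball of radius $M$ by a function with Fourier support in $B(1/M)$, we see that the integral of $|F|^2$ over any such ball is $O(M^D)$. The Lemma follows.
\end{proof}

We will use the Balog--Szemer\'edi--Gowers Theorem together with the Pl\"unnecke--Ruzsa inequalities, in the following form (see Sections 2.5 and 6.5 of \cite{TV}). Let $L\ge2$, and let $\Sigma$ be a finite subset of an abelian group with at least $|\Sigma|^3/L$ solutions of $s_1-s_2=s_3-s_4$. Then there exists $S\subset\Sigma$ with
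\begin{equation}\label{eq:BSG}
|S|\ge L^{-O(1)}|\Sigma|\quad\text{and}\quad|aS-bS|\le L^{O(a+b)}|S|\quad\text{for all }a,b\ge1,
\end{equation}
where the implied constants are absolute.

The next Lemma is close to a theorem of K. Hosseini and S. Lovett \cite{HL}, who pass to a subset in order to control the sumset of the large spectrum. As in \cite{HL}, we pigeonhole over thresholds and use Bourgain's observation that a large spectrum has large additive energy. The losses in \cite{HL} are exponential in the reciprocal of the threshold, and we need them to be polynomial.

\begin{lem}\label{lem:piece}
Let $j\ge1$ and $\delta>0$, and suppose that $D$ is large in terms of $A$, $j$ and $\delta$. There is a continuous $u:\R^D\to[0,1]$ with $\int u\,d\mu\ge R^{-D}$ and with the following property. If
\begin{equation}\label{eq:Xi}
\Xi=\Bigl\{\xi:\|\xi\|\le R^3,\ |\widehat{u\mu}(\xi)|\ge R^{-A}\int u\,d\mu\Bigr\},
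\end{equation}
then the part of $j\Xi$ in any ball of radius $1$ meets at most $R^{\delta D}$ cells.
\end{lem}

\begin{proof}
Let $k$ be an integer to be chosen. For $0\le i\le k$ put
\[
\sigma_i=R^{-5^iA},\qquad\Sigma_i=\{[\xi]:\|\xi\|\le3^iR^3,\ |\widehat\mu(\xi)|\ge\sigma_i\}.
\]
We have $|\Sigma_0|\ge1$ and $|\Sigma_k|\le R^{4D}$. Hence $|\Sigma_{i+1}|\le R^{4D/k}|\Sigma_i|$ for some $i<k$. Write
\[
\sigma=\sigma_i,\qquad\Sigma^+=\Sigma_{i+1}+\{-1,0,1\}^D,\qquad L=R^{4D/k+5^kA}.
\]
The constants in the exponents of $L$ below are absolute. Factors which do not depend on $R$ are absorbed into powers of $L$.

For $s\in\Sigma_i$ choose $\xi_s$ and $c_s$ with $[\xi_s]=s$, $\|\xi_s\|\le3^iR^3$, $|c_s|=1$ and $c_s\widehat\mu(\xi_s)\ge\sigma$. For nonempty $S\subset\Sigma_i$ let
\[
u_S(x)=\Bigl|\frac1{|S|}\sum_{s\in S}c_se(x\cdot\xi_s)\Bigr|^2.
\]
The Cauchy--Schwarz inequality and the expansion of the square give, respectively,
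\begin{equation}\label{eq:uS}
\int u_S\,d\mu\ge\sigma^2\quad\text{and}\quad|\widehat{u_S\mu}(\xi)|\le\frac1{|S|^2}\sum_{s,s'\in S}|\widehat\mu(\xi+\xi_s-\xi_{s'})|.
\end{equation}
First take $S=\Sigma_i$ and $\xi=0$. For a proportion at least $\sigma^2/2$ of the pairs $(s,s')$ we get $|\widehat\mu(\xi_s-\xi_{s'})|\ge\sigma^2/2\ge\sigma_{i+1}$, and hence $s-s'\in\Sigma^+$. So the number of solutions of $s_1-s_2=s_3-s_4$ in $\Sigma_i$ is at least
\[
\sigma^4|\Sigma_i|^4/(4|\Sigma^+|)\ge L^{-O(1)}|\Sigma_i|^3.
\]
From now on let $S\subset\Sigma_i$ be a set satisfying \eqref{eq:BSG}, and let $u=u_S$.

Let $\xi\in\Xi$. The average in \eqref{eq:uS} is then at least $\sigma^3$. Hence there exists $s'\in S$ such that $|\widehat\mu(\xi+\xi_s-\xi_{s'})|\ge\sigma^3/2\ge\sigma_{i+1}$ for at least $\sigma^3|S|/2$ elements $s\in S$. These frequencies have norm at most $3^{i+1}R^3$. Therefore $[\xi]-s'$ belongs to
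\[
\mathcal W=\{n\in\Z^D:|(n+S)\cap\Sigma^+|\ge\sigma^3|S|/2\}.
\]
Let $\mathcal F$ be a maximal subset of $\mathcal W$ for which the sets $n+S$, $n\in\mathcal F$, are disjoint. Then $|\mathcal F|\le2|\Sigma^+|/(\sigma^3|S|)\le L^{O(1)}$ and $\mathcal W\subset\mathcal F+S-S$. It follows that
\[
[j\Xi]\subset j\mathcal F+2jS-jS+\{0,\dots,j-1\}^D,
\]
and \eqref{eq:BSG} gives $|[j\Xi]+S|\le L^{O(j)}|S|$.

Let $\mathcal V$ be the set of $[\xi]$, where $\xi$ runs over the part of $j\Xi$ in a given unit ball. For any $n\in\Z^D$, the points $\xi_s$ with $s\in S\cap(n-\mathcal V)$ lie in a ball of radius $2$. By Lemma \ref{lem:sieve} there are $O(\sigma^{-2}R^{2A})$ of them. Thus
\[
|\mathcal V||S|\le|\mathcal V+S|\max_n|S\cap(n-\mathcal V)|\le L^{O(j)}|S|.
\]
Choose $k$ large in terms of $j$ and $\delta$. If $D$ is then large enough, we have $|\mathcal V|\le R^{\delta D}$ and $\sigma^2\ge R^{-D}$.
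\end{proof}

\begin{prop}\label{prop:decomp}
Let $j\ge1$, let $q$ be large in terms of $p,\eta,j$, and let $\mu,\nu$ be admissible. Then $\mu=\mu_0+\sum_{i\ge1}c_i\mu_i$ is a finite sum, where $\mu_0\ge0$ has mass at most $R^{-2}$, the other $\mu_i$ are probability measures, $c_i\ge0$ and $\sum c_i\le1$. Moreover, for each $i\ge1$ the following holds for all $y$ outside a set of $\nu$-measure at most $R^{-2}$. If $\kappa_{i,y}$ is the image of $\mu_i$ under $x\mapsto\ip xy$ and $\|t_0\|\le R^{-1+\eta/2}$, then $e(t_0\cdot a)\,d\kappa_{i,y}(a)$ is $j$-sparse.
\end{prop}

\begin{proof}
If $\mu$ has mass at least $R^{-A}$, then its normalisation satisfies \eqref{eq:spread}. Apply Lemma \ref{lem:piece} with $\delta=\eta/(4p)$, set aside the piece $u\mu$, and repeat with $(1-u)\mu$. Each step multiplies the mass by at most $1-R^{-D}$, so the process stops. This gives the decomposition. Fix a piece $\mu_i$ and let $\Xi$ be its set \eqref{eq:Xi}. This set is symmetric and contains $0$.

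Since $t\cdot\ip xy=x\cdot Jyt^*$, we have $\widehat\kappa_{i,y}(t)=\widehat\mu_i(Jyt^*)$. Call $y\in B(M)$ bad if $Jyt^*\in j\Xi$ for some $t$ with
\[
R^{-1+\eta/2}\le\|t\|\le R^{-\eta/2}.
\]
Rounding $t$ to a point of $R^{-1}\Z^r$ moves $Jyt^*$ by $O(1/M)$. There are $O(R^r)$ rounded points. Fix one, call it $t$ again, and let $s_1\ge\dots\ge s_p$ be its singular values. Then $R^{-1+\eta/2}\ll s_1\ll R^{-\eta/2}$.

The real linear map $y\mapsto Jyt^*$ has the singular values $s_k$, each with multiplicity $D/p$. So the $O(1/M)$-neighbourhood of the image of $B(M)$ is covered by $O(\prod_k(1+Ms_k)^{D/p})$ unit balls. In each of them $j\Xi$ meets at most $R^{\delta D}$ cells. The $y\in B(M)$ which are mapped within $O(1/M)$ of a given cell are covered by
\[
O\Bigl(\prod_k\min\{M,1+(Ms_k)^{-1}\}^{D/p}\Bigr)
\]
unit balls. Hence the bad $y$ belonging to $t$ have $\nu$-measure
\[
\ll R^{A+\delta D}\prod_{k=1}^p\Bigl(\frac{(1+Ms_k)\min\{M,1+(Ms_k)^{-1}\}}M\Bigr)^{D/p}.
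\]
Each fraction is at most $4$. The one with $k=1$ is at most $2/M+s_1+1/(M^2s_1)\ll R^{-\eta/2}$. Summing over $t$, we find that the bad set has measure $O(R^{r+A-\eta D/(4p)})$. This is at most $R^{-2}$ when $q$ is large.

Suppose that $y\in B(M)$ is not bad, and put
\[
\cT=\{t:Jyt^*\in\Xi\}+B(2R^{-1+\eta/2}).
\]
If $\|t\|<R^2$ and $|\widehat\kappa_{i,y}(t+t_0)|>R^{-A}$, then $Jy(t+t_0)^*\in\Xi$, so $t\in\cT$. This is \eqref{eq:S1}. An element of $j\cT$ has norm either less than $(2j+1)R^{-1+\eta/2}$ or greater than $R^{-\eta/2}-2jR^{-1+\eta/2}$. This gives \eqref{eq:S2}.
\end{proof}

\subsection{A mean value estimate for theta integrals.}\label{sub:theta}

Let $E\subset\R^r$ be nonempty, bounded, open and symmetric, and write $|E|$ for its measure. Let $\Lambda_E(\tau)$ be the norm of the operator on $L^2(E)$ with kernel $e(2\tau t_1\cdot t_2)$. Equivalently, $\Lambda_E(\tau)$ is the norm of the bilinear form
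\[
\mathcal B_\tau(\phi_1,\phi_2)=\int_E\int_E\phi_1(t_1)\phi_2(t_2)\,e(\tau\|t_1+t_2\|^2)\,dt_1\,dt_2.
\]
We compare it with the theta integral
\[
F_\tau(\zeta)=\int_{3E}e(\tau\|t\|^2+t\cdot\zeta)\,dt.
\]

\begin{lem}\label{lem:cube}
For all $\tau\in\R$, $\ |E|\,\Lambda_E(\tau)\le\|F_\tau\|_{L^3(\R^r)}^3$.
\end{lem}

\begin{proof}
Let $\phi_1,\phi_2\in L^2(E)$ be unit vectors. For $t_1,t_2,t_3\in E$ we have $t_1+t_2+t_3\in3E$ and
\[
\|t_1+t_2\|^2=\|t_1+t_2+t_3\|^2-2t_3\cdot t_1-2t_3\cdot t_2-\|t_3\|^2.
\]
For each fixed $t_3\in E$, Parseval's identity therefore gives
\[
|\mathcal B_\tau(\phi_1,\phi_2)|\le\int|F_\tau(\zeta)|\,|\widehat\phi_1\widehat\phi_2|(-\zeta-2\tau t_3)\,d\zeta.
\]
Averaging over $t_3$, we get $|\mathcal B_\tau(\phi_1,\phi_2)|\le\int|F_\tau|\Psi$, where
\[
\Psi(\zeta)=\frac1{|E|}\int_E|\widehat\phi_1\widehat\phi_2|(-\zeta-2\tau t_3)\,dt_3.
\]
By Plancherel's Theorem $\|\Psi\|_1\le1$. By the definition of $\Lambda_E$ and the symmetry of $E$,
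\[
\int_E|\widehat\phi_i(-\zeta-2\tau t_3)|^2dt_3\le\Lambda_E(\tau)^2,
\]
so $\|\Psi\|_\infty\le\Lambda_E(\tau)^2/|E|$. Now $\|\Psi\|_{3/2}\le\|\Psi\|_1^{2/3}\|\Psi\|_\infty^{1/3}$, and H\"older's inequality yields
\[
\Lambda_E(\tau)\le\|F_\tau\|_3\bigl(\Lambda_E(\tau)^2/|E|\bigr)^{1/3}.\qedhere
\]
\end{proof}

We will use the decoupling theorem of J. Bourgain and C. Demeter \cite[Theorem 1.1]{BD} at the exponent $3$. Since $r\ge4$, this is at least the critical exponent $2(r+2)/r$. After rescaling, the theorem says the following. Let $Y\ge1$, and let $\mathcal Q$ run over the unit cubes of the standard tiling of $\R^r$ which meet $B(Y)$. If $F^{\mathcal Q}$ is a function on $\R^{r+1}$ with frequencies in $\{(s,t):t\in\mathcal Q,\ |s-\|t\|^2|\le1\}$, then
\begin{equation}\label{eq:BD}
\Bigl\|\sum_{\mathcal Q}F^{\mathcal Q}\Bigr\|_3^3\ll Y^{r/2-2+\eta}\Bigl(\sum_{\mathcal Q}\|F^{\mathcal Q}\|_3^2\Bigr)^{3/2}.
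\end{equation}

\begin{cor}\label{cor:mean}
Suppose that $3E\subset B(Y)$ with $Y\ge1$, and that $3E$ has measure $O(v)$ in every unit cube. Then, for all $\tau_0\in\R$,
\[
\int_{\tau_0}^{\tau_0+1}\Lambda_E(\tau)\,d\tau\ll\frac{|3E|}{|E|}\,Y^{r-2+\eta}\,v.
\]
\end{cor}

\begin{proof}
Fix a Schwartz function $\phi$ on $\R$, with frequencies in $[-1,1]$ and $|\phi|\ge1$ on $[0,1]$. Let
\[
F^{\mathcal Q}(\tau,\zeta)=\phi(\tau-\tau_0)\int_{3E\cap\mathcal Q}e(\tau\|t\|^2+t\cdot\zeta)\,dt.
\]
The Hausdorff--Young inequality in $\zeta$ gives $\|F^{\mathcal Q}\|_3^2\ll|3E\cap\mathcal Q|^{4/3}\ll v^{1/3}|3E\cap\mathcal Q|$. Hence, by \eqref{eq:BD},
\[
\int_{\tau_0}^{\tau_0+1}\|F_\tau\|_3^3\,d\tau\ll Y^{r/2-2+\eta}v^{1/2}|3E|^{3/2}.
\]
Now use $|3E|\ll Y^rv$ and Lemma \ref{lem:cube}.
\end{proof}

\subsection{Bound for sparse measures.}\label{sub:sphere}

In this subsection $\beta$ is a $V$-bump with $R^{1/(8p)}\le V\le R^2$, and $\Phi(a)=\beta(\|a\|^2/R^2)$. Put $\Theta=R^2/V\ge1$.

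\begin{lem}\label{lem:Phi}
We have $\widehat\Phi\ll R^r$, and the following hold.
\begin{enumerate}
\item[(a)] If $\|t\|\le R^{-1+\eta}$, then $\widehat\Phi(t)\ll R^{r-2}$.
\item[(b)] If $R\|t\|\ge1$, then $\widehat\Phi(t)\ll_kR^r(R\|t\|)^{-(r+1)/2}(1+R\|t\|/V)^{-k}$ for all $k\ge0$.
\item[(c)] $\widehat\Phi(t)=\int_\R b(\tau)e(\tau\|t\|^2)\,d\tau$, where $b(\tau)\ll\Theta^{r/2-1}(1+|\tau|/\Theta)^{-2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal J(\|t\|)$ be the Fourier transform of the surface measure of the unit sphere. Then
\[
\widehat\Phi(t)=\frac{R^r}2\int\beta(u)\,u^{r/2-1}\mathcal J(R\|t\|\sqrt u)\,du,
\]
which gives the first bound. In case (a), the factor which multiplies $\beta$ has $\ell$-th derivative $O(R^{\ell\eta})$ near $u=1$. Subtracting its Taylor polynomial, we get $\widehat\Phi(t)\ll R^r(R^\eta/V)^\ell\le R^{r-2}$.

For $s\ge1/2$ one has $\mathcal J(s)=\operatorname{Re}(e(s)\mathcal J_1(s))$ with $\mathcal J_1^{(n)}(s)\ll_ns^{-(r-1)/2-n}$. Integrating by parts $n$ times gives
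\[
\widehat\Phi(t)\ll_nR^rV^{-1}(R\|t\|)^{-(r-1)/2}\bigl(V/(R\|t\|)\bigr)^n.
\]
The cases $n=1$ and $n=k+1$ give (b).

For (c), write $\Phi(a)=\int\widehat\beta(\sigma)e(-\sigma\|a\|^2/R^2)\,d\sigma$ and put $\tau=R^2/(4\sigma)$. The distributional Fourier transform of $e(-\sigma\|a\|^2/R^2)$ is $|2\tau|^{r/2}e(\tau\|t\|^2)$ times a constant of modulus $1$. This gives the formula, with
\[
|b(\tau)|=R^2|2\tau|^{r/2-2}|\widehat\beta(\sigma)|.
\]
The moment conditions imply $\widehat\beta(\sigma)\ll V^{-1}\min\{1,|\sigma|/V\}^\ell$. Thus $b(\tau)\ll\Theta|\tau|^{r/2-2}\min\{1,\Theta/|\tau|\}^\ell$. Since $r\ge4$ and $\ell\ge r/2$, the integral converges absolutely and the stated bound follows.
\end{proof}

\begin{prop}\label{prop:sphere}
Let $n=\lceil3r/\eta\rceil$ and $j=2\cdot6^n$. If $\kappa$ is $j$-sparse, then
\[
\int\Phi\,d\kappa\ll R^{-2+C\eta}.
\]
\end{prop}

\begin{proof}
The difference of two points of $6^n\cT$ lies in $j\cT$. By \eqref{eq:S2}, the part of $6^n\cT$ in a ball of diameter $R^{-\eta}$ has diameter at most $R^{-1+\eta}$. Hence
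\begin{equation}\label{eq:v}
6^n\cT\text{ has measure $O(v)$ in every unit cube, where }v=R^{-r+2r\eta}.
\end{equation}
Since $0\in\cT$, this applies to the smaller sumsets of $\cT$ as well.

As $\Phi$ is even, $\int\Phi\,d\kappa=\int\widehat\Phi\,\widehat\kappa$. If $\|t\|\ge R^2$, then $R\|t\|/V\ge\|t\|^{1/2}$, so this range is negligible by Lemma \ref{lem:Phi}(b). Together with \eqref{eq:S1} this gives
\begin{equation}\label{eq:off}
\int_{\R^r\setminus\cT}|\widehat\Phi\,\widehat\kappa|\ll R^{3r-A}\le R^{-2}.
\end{equation}

Suppose first that $V\le R$. By Lemma \ref{lem:Phi}(a), the ball $B(R^{-1+\eta})$ contributes $O(R^{-2+r\eta})$. On the rest of $\cT$ we have $\|t\|\ge R^{-\eta}$, so Lemma \ref{lem:Phi}(b) gives
\[
\widehat\Phi(t)\ll R^{r-(1-\eta)(r+1)/2}(1+\|t\|)^{-r-1}.
\]
By \eqref{eq:v} this part contributes $O(R^{-(r+1)/2+3r\eta})$, which is acceptable.

Now suppose that $V>R$, and let $Y=R^{\eta-1}V$, so that $1\le Y\le R^2$. Let $H_0=\cT\cap B(Y)$. We have $|H_0|\gg R^{-r}$ and $|6^nH_0|\ll R^{2r}$. Hence, for some $i<n$, the set $H=6^iH_0$ satisfies
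\[
|6H|\ll R^\eta|H|.
\]
Put $E=2H$ and $\Psi=|H|^{-1}\mathbf 1_E*\mathbf 1_H$. Then $0\le\Psi\le1$, and $\Psi=1$ on $H\supset H_0$. The range $\|t\|\ge Y$ is negligible by Lemma \ref{lem:Phi}(b). So \eqref{eq:off} and Lemma \ref{lem:Phi}(c) give
\[
\int\Phi\,d\kappa=\int_\R b(\tau)\int\widehat\kappa(t)\Psi(t)e(\tau\|t\|^2)\,dt\,d\tau+O(R^{-2}).
\]
Writing $e_a(t)=e(a\cdot t)$, the inner integral is
\[
\frac1{|H|}\int\mathcal B_\tau(e_a\mathbf 1_E,e_a\mathbf 1_H)\,d\kappa(a)\ll\Bigl(\frac{|E|}{|H|}\Bigr)^{1/2}\Lambda_E(\tau)\ll R^\eta\Lambda_E(\tau).
\]
We have $3E=6H\subset6^n\cT\cap B(6^nY)$ and $|3E|\ll R^\eta|E|$. Apply Corollary \ref{cor:mean} on each unit interval and sum, using the bound for $b$. The result is
\[
\int\Phi\,d\kappa\ll R^{2\eta}\Theta^{r/2}Y^{r-2+\eta}v+R^{-2}\ll R^{2-r+C\eta}V^{r/2-2}+R^{-2}.
\]
Since $V\le R^2$ and $r\ge4$, this proves the Proposition.
\end{proof}

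\begin{proof}[Proof of Theorem \ref{thm:bilinear}]
Take $j$ as in Proposition \ref{prop:sphere} and decompose $\mu$ by Proposition \ref{prop:decomp}. As $\Phi$ is bounded, the measure $\mu_0$ and the exceptional sets of $y$ contribute $O(R^{-2})$ in total. For all other pairs $(i,y)$, the integral with respect to $\mu_i$ is $O(R^{-2+C\eta})$ by Proposition \ref{prop:sphere}. Since $\sum c_i\le1$, the Theorem follows.
\end{proof}

\section{Proof of the main Theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:quat}]
Lemmas \ref{lem:bumps} and \ref{lem:unfold} and Theorem \ref{thm:bilinear} give
\[
S_R(f)-S_R(f_U)\ll R^{h-2+C\eta}.
\]
The term $S_R(f_U)$ is evaluated in Proposition \ref{prop:smooth}. Applying \eqref{eq:sandwich} with the radii $R$ and $\sqrt{R^2-1}$, we conclude that
\begin{equation}\label{eq:final}
\mathcal N(R)=\frac{c_0R^h}{\Vol(\Gamma\backslash G)}+O(R^{h-2+C\eta}).
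\end{equation}
The constant $C$ depends only on $p$, so we may choose $\eta=\eta(p,\epsilon)$ with $C\eta\le\epsilon$. All the conditions imposed on $q$ involve only $p$ and $\eta$. By \eqref{eq:norm}, $N(T)=\mathcal N(R)$ when $T^2=4R^2+q-3p$, and then $R^h=2^{-h}T^h+O(T^{h-2})$. This proves the Theorem, with $c_G=2^{-h}c_0$. If $p=1$, then $\|\ip z{\gamma w}\|$ is the hyperbolic cosine of the distance, and \eqref{eq:final} is the Corollary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The group $\Gamma$ is a lattice by \cite{BH}, so the only possible value of $c$ is positive. For an integer $n$ we have $N(\sqrt n)=N(\sqrt{n+1/2})$, whereas $cT^h$ changes by $\gg n^{(h-2)/2}$ between these two radii.
\end{proof}

\section{Volume and spectral estimates}\label{sec:volume}

\subsection{Volume estimates.}

\begin{lem}\label{lem:volume}
The following hold for $R\ge2$.
\begin{enumerate}
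\item[(a)] The set $\{g\in G:\|\ip o{go}\|\le R\}$ has volume $c_0R^h+O(R^{h-2})$, where $c_0>0$.
\item[(b)] For fixed $0\le\alpha<2\rho_p$, the integral of $e^{-\alpha\theta_p(g)}$ over this set is $O(R^{h-\alpha})$.
\item[(c)] Fix $g'\in G$. Uniformly in $g\in G$ and $1\le R'\le R$, there are $O(R^h(R'/R)^{2\rho_p})$ elements $\gamma\in\Gamma$ with $\theta_1(g\gamma g')\le\log R$ and $\theta_p(g\gamma g')\le\log R'$.
\end{enumerate}
\end{lem}

\begin{proof}
The radial part of Haar measure is a multiple of
\[
\prod_{i<k}\bigl(\sinh(\theta_i-\theta_k)\sinh(\theta_i+\theta_k)\bigr)^m\prod_i(\sinh\theta_i)^{m(q-p)}(\sinh2\theta_i)^{m-1}\,d\theta.
\]
In the variables $s_i=\cosh\theta_i$ this is a multiple of
\[
\prod_{i<k}(s_i^2-s_k^2)^m\prod_i(s_i^2-1)^{m(q-p+1)/2-1}s_i^{m-1}\,ds.
\]
Replace $s_i^2-1$ by $s_i^2$, and the condition $s_i\ge1$ by $s_i\ge0$. This changes the integral over $\|s\|\le R$ by $O(R^{h-2})$ and makes it homogeneous of degree $h$, which proves (a). Part (b) holds because the density in $\theta$ is $O(e^{2\rho\cdot\theta})$.

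For (c), choose a bounded neighbourhood $\mathcal O$ of $1$ such that the sets $\gamma g'\mathcal O$ are disjoint. Right multiplication by an element of $\mathcal O$ changes $\theta$ by $O(1)$. So the number in question is $\ll\int e^{2\rho\cdot\theta}d\theta$, where the integral is over $\theta_1\le\log R+O(1)$ and $\theta_p\le\log R'+O(1)$.
\end{proof}

\subsection{Spectral estimates}

Let $\Delta\ge0$ be the Laplacian of $G/K$. It is normalised so that the spherical function $\varphi_\alpha$ with real parameter $\alpha\in\R^p$ has eigenvalue $\|\rho\|^2-\|\alpha\|^2$. For $\alpha_1\ge\dots\ge\alpha_p\ge0$, Harish-Chandra's estimate (see \cite[Proposition 7.15]{Kn}) is
\begin{equation}\label{eq:HC}
\varphi_\alpha(d_\theta)\ll(1+\theta_1)^{O(1)}e^{(\alpha-\rho)\cdot\theta}.
\end{equation}
The next Lemma is assembled from standard facts. The use of commuting subgroups in its proof follows H. Oh \cite{Oh}.

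\begin{lem}\label{lem:decay}
Let $\varphi$ be the spherical function of a nontrivial irreducible unitary representation $\Pi$ of $G$, and let $\Delta\varphi=\lambda\varphi$. Then
\begin{enumerate}
\item[(a)] $\varphi(d_\theta)\ll(1+\theta_1)^{O(1)}e^{-2\theta_p}$;
\item[(b)] if $\lambda>\|\rho\|^2$, then $\varphi(d_\theta)\ll(1+\theta_1)^{O(1)}e^{-\rho_p\theta_p/2}$.
\end{enumerate}
Both bounds are uniform in $\Pi$.
\end{lem}

\begin{proof}
For $G=Sp(1,q)$, B. Kostant \cite{Ko} showed that the parameter of $\varphi$ is either imaginary, or real and of size at most $\rho_1-2$. In the first case $|\varphi|\le\varphi_0$. So (a) follows from \eqref{eq:HC}.

Let $p\ge2$. For $q\ge3p$, the group $G\supset SO_0(p,q)$ contains $p$ commuting copies of $L=SO_0(1,3)$. The $i$-th copy acts on the coordinates $i$, $p+i$ and two further negative coordinates. Let $l_s\in L$ be the hyperbolic rotation by $s$, and let $\mathcal P^{(i)}_s$ be the average of $\Pi$ over the double coset $SO(3)\,l_s\,SO(3)$ in the $i$-th copy. If $\mathbf v$ is the $K$-fixed unit vector, then $\varphi(d_\theta)$ is the inner product of $\mathcal P^{(1)}_{\theta_1}\cdots\mathcal P^{(p)}_{\theta_p}\mathbf v$ with $\mathbf v$. It is therefore enough to prove
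\begin{equation}\label{eq:Ps}
\|\mathcal P_s^{(i)}\|_{\mathrm{op}}\ll(1+s)e^{-s}.
\end{equation}
Since $p\ge2$, each copy of $L$ lies in a subgroup $L\ltimes\R^4\subset SO_0(2,4)$ of $G$. By the Howe--Moore Theorem \cite{HM}, $\R^4$ fixes no nonzero vector. By Mackey's theory, $\Pi|_L$ is then a direct integral of spaces of $L^2$ sections of unitary bundles over $L$-orbits in $\R^4\setminus\{0\}$. Each of these orbits has an invariant measure. Taking pointwise norms of sections, it suffices to bound the same average acting on scalar functions on an orbit. This operator is self-adjoint.

Let $\xi\in\R^4$ be a unit vector and let $\zeta=k\xi$, with $k$ uniformly distributed in $SO(3)$. Then $\|l_s\zeta\|\gg\max\{e^s|\zeta_0+\zeta_1|,e^{-s}\}$. The variable $\zeta_0+\zeta_1$ is uniformly distributed on the interval with centre $\xi_0$ and radius $(1-\xi_0^2)^{1/2}$. So it lies in $[-u,u]$ with probability $O(u)$, and
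\[
\int_{SO(3)}\|l_sk\xi\|^{-1}dk\ll(1+s)e^{-s}.
\]
Schur's test with the function $\|\xi\|^{-1}$ now gives \eqref{eq:Ps}, and hence (a).

For (b) we use the reduction to real infinitesimal character \cite[Theorem 16.10]{Kn}. It shows that $\Pi$ either has real infinitesimal character or is unitarily induced from a proper parabolic subgroup. In the first case the parameter of $\varphi$ is real, so $\lambda\le\|\rho\|^2$. In the second case, taking pointwise norms bounds $|\varphi|$ by the spherical function of the representation induced from the trivial one. Its parameter is the half sum of the positive roots of the Levi subgroup. For some $k\ge1$, the coordinates of this parameter are $\rho_{k+1},\dots,\rho_p$ together with $k$ numbers of size at most $C$. When $q$ is large, its dominant conjugate $\alpha$ therefore satisfies $\alpha_i\le\rho_i$ for all $i$, and $\alpha_p\le\rho_p/2$. Now apply \eqref{eq:HC}.
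\end{proof}

\begin{prop}\label{prop:smooth}
With $U$ as in Lemma \ref{lem:bumps},
\[
S_R(f_U)=\frac{c_0R^h}{\Vol(\Gamma\backslash G)}+O(R^{h-2+\eta}).
\]
\end{prop}

\begin{proof}
The function $k(g)=f_U(\|\ip o{go}\|^2/R^2)$ is smooth, compactly supported and bi-$K$-invariant. It acts by convolution on $L^2(\Gamma\backslash G)^K$, and $S_R(f_U)$ is the value of the kernel of this operator at $(g_1^{-1},g_2)$. The constant functions contribute $\int k/\Vol(\Gamma\backslash G)$. Since $\|f_U'\|_1\ll1$, Lemma \ref{lem:volume}(a) gives
\[
\int_Gk=-c_0R^h\int f_U'(u)u^{h/2}\,du+O(R^{h-2})=c_0R^h+O(R^{h-2}).
\]
In the last step we used two facts. The function $-f'$ is a probability density on $[1,1+R^{-2}]$, and averaging against $\psi_U$ changes $u^{h/2}$ by $O(U^{-\ell})=O(R^{-2})$ near $u=1$.

Let $d=mpq$ be the dimension of $G/K$ and let $n=\lfloor d/4\rfloor+1$. By local elliptic regularity, evaluation of $(1+\Delta)^{-n}F$ at a fixed point is a bounded functional of $F\in L^2(\Gamma\backslash G)^K$. Applying this in both variables, the rest of the kernel is
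\[
\ll\sup_\varphi\,(1+\lambda)^{2n}\Bigl|\int_Gk\varphi\Bigr|,
\]
where $\varphi$ and $\lambda$ are as in Lemma \ref{lem:decay}. If $\lambda\le\|\rho\|^2$, this quantity is $O(R^{h-2+\eta})$ by Lemmas \ref{lem:decay}(a) and \ref{lem:volume}(b).

Suppose that $\lambda>\|\rho\|^2$. All invariant derivatives of $\|g\|^2$ are $O(\|g\|^2)$, so \eqref{eq:norm} gives $(1+\Delta)^{2n}k\ll U^{4n}\ll R^{mq/8+1}$. By Lemmas \ref{lem:decay}(b) and \ref{lem:volume}(b),
\[
(1+\lambda)^{2n}\int_Gk\varphi=\int_G\bigl((1+\Delta)^{2n}k\bigr)\varphi\ll R^{h+mq/8+1-\rho_p/2+\eta}.
\]
Since $\rho_p/2\ge m(q-p)/4$, this is $O(R^{h-2})$ when $q$ is large.
\end{proof}

\end{document}
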